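\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Laplace spectrum of random complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Laplacian on the common zero set of $k$ random holomorphic sections of a high power of a positive line bundle over a projective manifold of dimension $m>k$. We prove that its spectrum converges to the spectrum of the ambient manifold multiplied by $(m-k)/m$. The error estimate is uniform over all eigenvalues and its exponent is optimal. We also obtain an isoperimetric inequality whose constant does not depend on the degree. In particular, the spectral gap and the Cheeger constant stay bounded away from zero, and the diameter stays bounded.
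\end{abstract}

\maketitle

\section{Introduction}

Recall that all smooth curves of degree $N$ in $\Pp^2$ have the same genus and the same Fubini--Study area. Their other metric invariants vary widely. The first eigenvalue of the Laplacian tends to zero when the curve approaches a union of lines, and the diameter has no bound independent of the degree \cite{Bog}. It is then natural to ask how these invariants behave for a random curve, and more generally for a random complete intersection. Ancona and Gayet \cite{AG} showed that with high probability the spectral gap is at least $\exp(-N^{C})$. This leaves open whether the gap tends to zero at all. In this work we show that it does not, and we determine the limit of every eigenvalue.

Our starting point is the self-averaging of zero currents in every codimension, as developed in \cite{Bay} by means of potentials and Bergman kernels. We use it as a statement about energy. The Dirichlet form of a complex submanifold $Z$, evaluated on functions of the ambient space, is a pairing of the current $[Z]$ with a test form. Self-averaging therefore gives upper bounds for eigenvalues. For lower bounds one has to exclude functions of small energy that take different values on nearby sheets of $Z$. We do this with a local version of the Lefschetz connectedness theorem.

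\subsection{Statement of results}
Let $X$ be a connected compact complex manifold of dimension $m\ge2$, and let $L\to X$ be a smooth Hermitian holomorphic line bundle whose first Chern form $\omega$ is K\"ahler. We fix $1\le k\le m-1$ and put $n=m-k$. Submanifolds of $X$ carry the metric induced by $\omega$. For a compact Riemannian manifold $Y$ we write
$$0=\lambda_0(Y)\le\lambda_1(Y)\le\lambda_2(Y)\le\dots$$
for the eigenvalues of the nonnegative Laplacian $\Delta_Y$ on functions, repeated according to multiplicity.

\subsection*{Randomization of $H^0(X,L^N)$}
Fix any orthonormal basis $S_1,\dots,S_{d_N}$ of $H^0(X,L^N)$ for the $L^2$ product given by the volume form $\omega^m/m!$. We consider
$$s=(s^1,\dots,s^k),\qquad s^i=N^{-m/2}\sum_{j=1}^{d_N}a^i_jS_j,\qquad Z_N=\{s=0\},$$
where $a=(a^i_j)$ is a random vector in $\C^{kd_N}$. We assume that there are constants $C_p$ and $C'_l$, independent of $N$, such that
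\begin{equation}\tag{$A1$}
\mathbb E|\la a,u\ra|^p\le C_p\quad\text{for every $p\ge1$ and every unit vector $u$,}
\end{equation}
and such that, for every $l\geq 1$ and every complex subspace $W$ of dimension $l$,
\begin{equation}\tag{$A2$}
\text{the orthogonal projection of $a$ to $W$ has a density bounded by $C'_l$.}
\end{equation}
Standard complex Gaussian coefficients satisfy both conditions, and so do many others (Proposition \ref{iid}).

We say that a sequence of events holds \emph{with overwhelming probability} if, for every $\gamma>0$, its probability is at least $1-N^{-\gamma}$ for all large $N$. By the Borel--Cantelli lemma such events hold almost surely for all large $N$, however the different degrees are coupled.

\begin{thm}\label{main}
Assume $(A1)$ and $(A2)$, and let $\epsilon>0$. With overwhelming probability $Z_N$ is smooth and connected, and
\begin{equation}\label{maineq}
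\Big|\frac1{\lambda_j(Z_N)}-\frac{m}{n\,\lambda_j(X)}\Big|\le N^{-1+\epsilon}\qquad\text{for all }j\ge1 .
\end{equation}
In particular, almost surely $\lambda_j(Z_N)\to\frac nm\lambda_j(X)$ for every $j$.
\end{thm}

Thus $Z_N$, which has real dimension $2n$, has the spectrum of a manifold of real dimension $2m$ for the first $N^{m-\epsilon}$ eigenvalues, up to a relative error tending to zero. The exponent $-1$ in (\ref{maineq}) cannot be lowered (Remark \ref{sharp}). The ambient dimension also governs the isoperimetry of $Z_N$.

\begin{thm}\label{iso}
Assume $(A1)$ and $(A2)$, and let $q>2m$. There is $c>0$, depending only on $(X,\omega)$ and $q$, such that with overwhelming probability
$$\frac{\Area(\partial\Omega)}{\Vol(Z_N)}\ge c\Big(\frac{\Vol(\Omega)}{\Vol(Z_N)}\Big)^{1-1/q}$$
for every smoothly bounded open set $\Omega\subset Z_N$ with $\Vol(\Omega)\le\frac12\Vol(Z_N)$. In particular, the Cheeger constant of $Z_N$ is at least $c$, and its intrinsic diameter is at most $2q/c$.
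\end{thm}

Both theorems are deduced from three deterministic properties of $s$, listed in Definition \ref{reg}. Condition $(A2)$ excludes discrete coefficients, about which we make no claim.

\subsection{Comparison with the results in the literature}
The closest earlier work known to us is \cite{AG}. For Gaussian sections it gives, with high probability, polynomial bounds for the injectivity radius and the curvature, and the lower bound $\exp(-N^C)$ for the gap. It also bounds the diameter of every smooth hypersurface of degree $N$ in projective space by $CN^3$. Theorems \ref{main} and \ref{iso} replace the last two bounds, for random submanifolds, by constants. We are not aware of an earlier result identifying the limit of a nonzero eigenvalue of $Z_N$. For comparison, a random hyperbolic surface of large genus in the Weil--Petersson model has a uniform spectral gap and a diameter of logarithmic order \cite{Mir}.

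Equidistribution of random zeros was proved in \cite{SZ}, with speed and in every codimension in \cite{DS}, and for sparse systems with general coefficients in \cite{Bay}. Proposition \ref{sa} is a local quantitative form of these results. Equidistribution alone gives no spectral gap, since smooth curves extremely close to a union of random lines equidistribute as well.

We borrow three further ideas. Quantitative transversality at the scale $N^{-1/2}$ comes from Donaldson \cite{Don}, and polynomial nondegeneracy of random sections is also the basis of \cite{AG}. The Morse index computation in Proposition \ref{lef} is that of the classical proofs of the Lefschetz theorem \cite{AF,Bott,Som}. Finally, the constant $n/m$ is explicit because holomorphic coordinates are harmonic on $Z_N$, so that no corrector is needed. The same phenomenon occurs for random walks in balanced environments \cite{Law}.

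\begin{example}
Let $X=\Pp^m$, with the Fubini--Study metric in which lines have area one. Its eigenvalues are $4\pi l(l+m)$, $l\geq 0$. Bourguignon, Li and Yau \cite{BLY} proved that an $n$-dimensional complex submanifold not contained in a hyperplane satisfies
$$\lambda_1\le 4\pi n\,\frac{m+1}{m}$$
for every K\"ahler metric in the class of $\omega$. By Theorem \ref{main}, random complete intersections attain this bound asymptotically, for every $1\le n<m$.

For a random plane curve of degree $N$, the eigenvalues converge to the numbers $2\pi l(l+2)$, with multiplicities $(l+1)^3$. In particular $\lambda_1,\dots,\lambda_8\to6\pi$. The supremum of $\lambda_1\cdot\Area$ over the conformal class of the curve is therefore $6\pi N(1+O(N^{-1+\epsilon}))$.
\end{example}

\subsection{Connection with toric varieties}
Let $P\subset\mathbb R^m$ be an integral Delzant polytope and let $(X_P,L)$ be the associated polarized toric manifold. Sections of $L^N$ are Laurent polynomials with exponents in $NP$. If the metric on $L$ is torus invariant, the normalized monomials form an orthonormal basis. Theorems \ref{main} and \ref{iso} then describe the intrinsic geometry of the zero set in $X_P$ of $k<m$ random sparse polynomials.

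\section{Preliminaries}

We use $dd^c=\frac i\pi\partial\bar\partial$, and we put
$$h=N^{-1/2},\qquad R=\log N.$$
The degree $N$ is always assumed large. The constants $C,c>0$ do not depend on $N$ or $s$. They depend on the parameter $J$ introduced below only when this is shown by a subscript. The metric $\omega_N=N\omega$ is called the \emph{rescaled metric}, and $B_N(x,r)$ denotes its balls.

\subsection{Charts and Bergman kernels}\label{charts}
Around each $x\in X$ choose holomorphic coordinates $y$ and a holomorphic frame $e$ of $L$ such that $-\log\|e\|=\frac\pi2|y|^2+O(|y|^3)$, with bounds uniform in $x$. The \emph{chart at $x$} is $z=\sqrt N y$. In it we write
$$s=\tilde s\,e^{\otimes N},\qquad\|s\|=|\tilde s|e^{-\varphi},\qquad dd^c\varphi=\omega_N ,$$
where $\tilde s$ is holomorphic with values in $\C^k$. On $\{|z|\le N^{1/10}\}$ the rescaled metric is Euclidean up to a factor $1+o(1)$. On $\{|z|\le2\}$ the function $\varphi$ and its derivatives are bounded.

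Let $K_N$ be the Bergman kernel of $H^0(X,L^N)$. We use two standard facts \cite{MM1,MM2}. In the chart at $x$ and the frame $e^{\otimes N}$,
\begin{equation}\label{berg1}
N^{-m}K_N(z,w)\to e^{\pi z\cdot\bar w}
\end{equation}
locally uniformly, and uniformly in $x$. Moreover,
\begin{equation}\label{berg2}
N^{-m}\|K_N(x,x')\|\le Ce^{-c\sqrt N\dist_\omega(x,x')}.
\end{equation}

\subsection{Analysis on complex submanifolds}
If $Z\subset X$ is a complex submanifold of dimension $n$ and $G\in C^\infty(X)$, then
\begin{equation}\label{lap}
(\Delta_ZG)\,\omega^n=-2\pi n\,dd^cG\wedge\omega^{n-1}\quad\text{on }Z.
\end{equation}
In particular $|\Delta_ZG|\le C|\nabla^2G|$, where $\nabla^2G$ is the ambient Hessian. This bound does not involve the curvature of $Z$.

Embed $X$ isometrically in a Euclidean space. Since $Z$ is minimal in $X$, its mean curvature in that space is bounded independently of $Z$. For compact $Z$, the Michael--Simon inequality \cite{MS} therefore gives
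\begin{equation}\label{MS}
\|f\|_{L^{2n/(2n-1)}(Z)}\le C\big(\|\nabla f\|_{L^1(Z)}+\|f\|_{L^1(Z)}\big),
\end{equation}
with $C$ independent of $Z$. We also use Lelong's inequality: for $x\in Z$ and $r\le1$, the rescaled volume of $Z\cap B_N(x,r)$ is at least $cr^{2n}$.

\subsection{Transversality}
In this subsection lengths and volumes are rescaled. Let $Ds(x):T_xX\to(L^N_x)^{\oplus k}$ be the Chern derivative of $s$. Let $\varrho(x)$ be the smallest of its $k$ singular values, and put
$$\tau(x)=\|s(x)\|+\varrho(x).$$
If $\sup_X\|s\|\le M$, then Cauchy's estimates show that $\|Ds\|\le CM$ and that $\tau$ is $CM$-Lipschitz.

\begin{lem}\label{ift}
There is $c_0>0$ with the following property. Let $\sup_X\|s\|\le M$ with $M\ge1$, let $0<\eta\le1$, and put $\theta=c_0\eta/M$. Suppose that $\tau(x)\ge\eta$ and $\|s(x)\|\le\theta\eta$, and let $Z=\{s=0\}$. Then:
\begin{itemize}
\item[(i)] $\dist(x,Z)\le C\|s(x)\|/\eta$;
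\item[(ii)] the set $\{\|s\|\le t\}\cap B_N(x,\theta)$ has volume at most $C(t/\eta)^{2k}$;
\item[(iii)] if $x\in Z$, there is an open set $D_x\subset Z$ with
$Z\cap B_N(x,\theta)\subset D_x\subset B_N(x,3\theta)$ which is $2$-bi-Lipschitz to a ball of radius $2\theta$ in $\C^n$.
\end{itemize}
\end{lem}

\begin{proof}
In the chart at $x$ we have $d\tilde s(0)=Ds(x)$ and $\varrho(x)\ge\eta/2$. After a unitary change of coordinates, $z=(z',z'')\in\C^n\times\C^k$ and $\ker d\tilde s(0)=\{z''=0\}$. The matrix $Q=\partial\tilde s/\partial z''(0)$ satisfies $\|Q^{-1}\|\le2/\eta$.

Put $\Psi(z)=(z',Q^{-1}\tilde s(z))$. Then $\|d\Psi-I\|\le CM|z|/\eta\le1/10$ on $\{|z|\le10\theta\}$, if $c_0$ is small. So $\Psi$ is bi-Lipschitz on this ball, and its image contains the ball of radius $9\theta$ about $\Psi(0)$. We have $|\Psi(0)|\le2\|s(x)\|/\eta\le2\theta$, and $\Psi$ maps $Z$ to $\{z''=0\}$. This gives (i) and (ii). For (iii), take $D_x=\Psi^{-1}(\{|z'|<2\theta\}\times\{0\})$.
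\end{proof}

\section{Regular sections and self-averaging}

We first give examples of admissible coefficients.

\begin{prop}[i.i.d.\ coefficients]\label{iid}
Suppose that the real and imaginary parts of all the $a^i_j$ are independent copies of a fixed centered random variable, which has a bounded density and finite moments of all orders. Then $(A1)$ and $(A2)$ hold.
\end{prop}

\begin{proof}
Condition $(A1)$ follows from the Marcinkiewicz--Zygmund and Minkowski inequalities. By \cite[Theorem 1.1]{RV}, if a real vector has independent coordinates with densities at most $K$, then its projection to a real subspace of dimension $l$ has density at most $(CK)^l$. This gives $(A2)$.
\end{proof}

\begin{defn}\label{reg}
Let $0<\alpha<1/20$ and $J\in\mathbb N$. Put $M=N^\alpha$ and $\eta=M^{-(4m+2m^2)}$. We call $s$ \emph{$(\alpha,J)$-regular} if:
\begin{itemize}
\item[(R1)] $\|s\|\le M$ on $X$;
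\item[(R2)] $\tau\ge N^{-J}$ on $X$;
\item[(R3)] no ball $B_N(x,M)$ contains $J$ points of $\mathcal B=\{\tau\le\eta\}$ whose mutual rescaled distances are all at least $R$.
\end{itemize}
\end{defn}

Condition (R2) makes the zero set smooth. Condition (R3) says that the places where it is close to being singular are sparse.

\begin{prop}\label{prob}
Assume $(A1)$ and $(A2)$. For every $\alpha$ and $\gamma$ there is $J$ such that, for large $N$, the section $s$ is $(\alpha,J)$-regular with probability at least $1-N^{-\gamma}$.
\end{prop}

\begin{proof}
By $(A1)$ and (\ref{berg2}), $\mathbb E\|s(x)\|^p$ is bounded uniformly in $x$ and $N$, for each $p$. The sub-mean value inequality in the charts bounds $\sup\|s\|^p$ by a constant times $N^m\int_X\|s\|^p\omega^m$. So (R1) fails with probability $O(N^{m-\alpha p})$, for every $p$.

Let $x_1,\dots,x_J$ have mutual rescaled distances at least $R/2$. In unitary frames, the vector $(s(x_i),Ds(x_i))_{i\le J}$ equals $Ta$ for a linear map $T$. By (\ref{berg1}), (\ref{berg2}) and Cauchy's estimates, $TT^*$ converges, uniformly in the points, to a diagonal matrix with entries $1$ and $\pi$. By $(A2)$, the vector $Ta$ has density at most $C_J$.

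If a $k\times m$ matrix has a singular value at most $Ct$, then one of its rows lies within $C\sqrt k\,t$ of the span of the others. Hence, for $t\le1$, the jets with $\tau\le Ct$ and $\|Ds\|\le CM$ form a set of volume at most
$$Ct^{2k}\,t^{2(m-k+1)}M^{2km}\le Ct^{2m+2}M^{2m^2}.$$

Take a maximal $(t/M)$-separated subset of $X$ for the rescaled metric. Under (R1), a point with $\tau\le t$ is within $t/M$ of a point of this net with $\tau\le Ct$. The net has at most $CN^m(M/t)^{2m}$ points, and at most $C(M^2/t)^{2m}$ of them lie in any ball of radius $3M$.

With $t=N^{-J}$ and a single point, we see that (R1) holds and (R2) fails with probability at most $CN^{m-2J}M^{2m+2m^2}$. With $t=\eta$ and $J$ points, we see that (R1) holds and (R3) fails with probability at most
$$C_JN^m\big(\eta^2M^{4m+2m^2}\big)^J=C_JN^m\eta^J.$$
It remains to take $J$ large.
\end{proof}

From now on $s$ is a fixed $(\alpha,J)$-regular section and $Z=\{s=0\}$. We write
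$$U\prec U'\quad\text{if}\quad U\le N^{C\alpha}U',\ \text{with $C$ depending only on $m$,}$$
for all $N$ larger than a threshold that may depend on $\alpha$ and $J$ but not on $s$. Constants $C_J$ and powers of $\log N$ are absorbed by this notation. Since $C$ does not depend on $J$, we may choose $\alpha$ first, as small as we need, and then choose $J$ by Proposition \ref{prob}.

Let $V=\int_X\omega^m$. The normalized volume measures of $X$ and $Z$ are
$$\nu=V^{-1}\omega^m,\qquad\mu=V^{-1}N^{-k}[Z]\wedge\omega^n.$$
We shall compare the Dirichlet forms
$$\E_Z(f,g)=\int\la\nabla f,\nabla g\ra_Z\,d\mu,\qquad \E_X(F,G)=\frac nm\int\la\nabla F,\nabla G\ra\,d\nu ,$$
and we abbreviate $\E_Z(f,f)$ to $\E_Z(f)$ and $\E_X(F,F)$ to $\E_X(F)$. Lower case functions $f,w$ live on $Z$, and their gradients are intrinsic. For functions on $X$, the symbol $\nabla^l$ denotes ambient derivatives.

\begin{prop}[Local self-averaging]\label{sa}
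There is a positive measure $\beta$ on $X$ such that
\begin{equation}\label{mass}
(\mu+\beta)(B_N(x,1))\prec h^{2m}\qquad\text{for all }x\in X,
\end{equation}
and such that for all $F,G\in C^\infty(X)$
\begin{align}
\Big|\int F\,d\mu-\int F\,d\nu\Big|&\le Ch^2\int|\nabla^2F|\,d\beta,\label{sa1}\\
|\E_Z(F,G)-\E_X(F,G)|&\le Ch^2\int|\nabla^2F|\,|\nabla^2G|\,d\beta.\label{sa2}
\end{align}
\end{prop}

\begin{proof}
Put $u=\log\|s\|$ and $\Theta=\omega_N+dd^cu$. Locally $\Theta=dd^c\log|\tilde s|\ge0$. Since $s$ is transverse to zero, the forms $\Theta^i$ and $u\Theta^i$ are integrable for $i<k$, and King's formula gives $\Theta^k=[Z]$ \cite[Ch.~III]{Dem}. A telescoping sum yields
$$[Z]-\omega_N^k=dd^c\Big(u\sum_{i=0}^{k-1}\Theta^i\wedge\omega_N^{k-1-i}\Big).$$
Define $\beta=N^{-m}|u|\sum_{i<k}\Theta^i\wedge\omega_N^{m-i}$. For every smooth $(n,n)$-form $\Phi$ we obtain
\begin{equation}\label{cur}
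|\la N^{-k}[Z]-\omega^k,\Phi\ra|\le Ch^2\int|dd^c\Phi|\,d\beta .
\end{equation}
The choice $\Phi=F\omega^n$ gives (\ref{sa1}). Next take $\Phi=F\,dd^cG\wedge\omega^{n-1}$. By (\ref{lap}), and the same identity on $X$,
$$\E_Z(F,G)=-\frac{2\pi n}V\la N^{-k}[Z],\Phi\ra,\qquad\E_X(F,G)=-\frac{2\pi n}V\la\omega^k,\Phi\ra .$$
Since $dd^c\Phi=dd^cF\wedge dd^cG\wedge\omega^{n-1}$, we get (\ref{sa2}).

To prove (\ref{mass}), fix $i<k$ and let $T=J'\log N$, where $J'$ is a large constant depending on $J$. In the chart at $x$, the function $\varphi+\max(u,-T)$ is plurisubharmonic and is bounded by $CT$ on $\{|z|\le2\}$. Its $dd^c$ equals $\Theta$ on $\{u>-T\}$. The Chern--Levine--Nirenberg inequality gives
$$\int_{B_N(x,1)\cap\{u>-T\}}|u|\,\Theta^i\wedge\omega_N^{m-i}\le CT^{i+1}.$$
On $\{u\le-T\}$ we use $\Theta\le CM^2\|s\|^{-2}\omega_N$. Apply Lemma \ref{ift}(ii), with $N^{-J}$ in place of $\eta$, to a covering of this set by small balls centered in it. For $t\ge T$, the rescaled volume of $B_N(x,1)\cap\{u\le-t\}$ is then at most $N^{C_J}e^{-2kt}$, with $C_J$ independent of $J'$. As $i<k$, the set $\{u\le-T\}$ contributes at most $N^{C_J}e^{-T}\le1$ to the integral.

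This proves (\ref{mass}) for $\beta$. For $\mu$, apply (\ref{sa1}) to a cutoff function at scale $h$.
\end{proof}

\section{Local connectedness}

In this section lengths, gradients and volumes are rescaled, except in the statement of Proposition \ref{poin} and in \S\ref{avsec}.

\subsection{A local Lefschetz theorem}

\begin{prop}\label{lef}
Every ball $B_N(x,R)$ meets $Z$. Any two points of $Z\cap B_N(x,3R)$ can be joined by a path in $Z\cap B_N(x,10R)$.
\end{prop}

\begin{proof}
In the chart at $x$, on $\{|z|\le12R\}\setminus Z$, consider
$$\phi=\log\|s\|+|z|^2=\log|\tilde s|-(\varphi-|z|^2).$$
The function $\varphi-|z|^2$ is strictly plurisubharmonic, because $\pi/2>1$. The Levi form of $\log|\tilde s|$ vanishes on the complex subspace $\{\xi:d\tilde s(\xi)\in\C\tilde s\}$, whose dimension is at least $n+1\ge2$. So the Levi form of $\phi$ is negative definite on a complex plane $W$.

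It follows that the real Hessian $H$ of $\phi$ has at least two negative eigenvalues. Otherwise $H\ge0$ on a real hyperplane of $W$. That hyperplane contains a complex line $\C\xi$, and this contradicts $H(\xi)+H(i\xi)<0$.

For the first assertion, let $r=R/2$ and suppose that $Z$ misses $\{|z|\le r\}$. Then $\phi$ attains its minimum over this ball on the boundary. At such a point $\|s\|\le Me^{-r^2}$, which is smaller than any power of $1/N$. By (R2) and Lemma \ref{ift}(i), there is a point of $Z$ within distance $1$ of it.

For the second assertion, let $r=4R$ and $b=r^2+\log M+1$. The segment between the two given points lies in $\{|z|\le r\}$, so $\phi<b$ on it. Here we set $\phi=-\infty$ on $Z$. Put
$$\mathcal T=\{\|s\|\le e^{-r^2}\},\qquad Y=\{|z|\le3r,\ \phi\le b,\ \|s\|\ge e^{-r^2}\}.$$
On $Y$ we have $|z|^2\le b+r^2$, so $Y$ is a compact subset of $\{|z|<2r\}$. Where $\|s\|=e^{-r^2}$, condition (R2) gives
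$$|\nabla\log\|s\||\ge\varrho/\|s\|\ge\tfrac12N^{-J}e^{r^2},$$
which is much larger than $|\nabla|z|^2|$. Hence $-\nabla\phi$ crosses $\partial\mathcal T$ transversally and points into $\mathcal T$. Adding a small generic real linear function to $\phi$ preserves all these properties and makes the critical points nondegenerate.

A trajectory of $-\nabla\phi$ starting in $Y$ either reaches $\mathcal T$ or converges to one of the finitely many critical points in $Y$. The stable manifolds of these points have codimension at least two. Perturb the segment, keeping its endpoints fixed, so that it avoids them. Leave the points of this path that lie in $\mathcal T$ fixed, and move every other point along the flow until it first meets $\mathcal T$. By transversality the result is a continuous path in $\mathcal T\cap\{|z|\le2r\}$ with the same endpoints.

Finally put $\theta_0=c_0N^{-J}/M$, and divide this path into steps of length at most $\theta_0/10$. By Lemma \ref{ift}(i), each vertex is within $\theta_0/10$ of a point of $Z$. By Lemma \ref{ift}(iii), two consecutive such points lie in a common connected patch $D_y$. This gives the required path in $Z$.
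\end{proof}

\subsection{A Poincar\'e inequality}
Put $\ell=10^{-J}M$. For large $N$ we have $\ell\ge100R$.

\begin{prop}\label{poin}
Let $p\in\{1,2\}$. For every $x\in X$ and $f\in C^\infty(Z)$ there is a number $c_x$ such that, with the gradient taken for the metric $\omega$,
$$\int_{B_N(x,\ell)}|f-c_x|^p\,d\mu\prec h^p\int_{B_N(x,M)}|\nabla f|^p\,d\mu .$$
\end{prop}

\begin{proof}
We work in the rescaled metric, where the factor $h^p$ disappears.

\textbf{Step 1: a shell avoiding $\mathcal B$.} By (R3), the set $\mathcal B\cap B_N(x,M)$ is covered by at most $J-1$ balls of radius $R$. Consider the $J$ shells
$$\{\rho/2\le\dist(x,\cdot)\le3\rho\},\qquad\rho=10^{-i}M,\quad1\le i\le J.$$
They are more than $2R$ apart, so one of them misses $\mathcal B$. Fix its parameter $\rho\ge\ell$, and put $\Sigma=\{\rho\le\dist(x,\cdot)\le2\rho\}$.

\textbf{Step 2: the inequality on $\Sigma$.} The set $\Sigma$ is connected. Join two points of $Z\cap\Sigma$ by a chain of points of $\Sigma$ with steps at most $R$, and apply both parts of Proposition \ref{lef} along the chain. This shows that $Z\cap\Sigma$ lies in a single component $Z_0$ of $Z\cap\{\dist(\cdot,\Sigma)\le10R\}$.

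On $Z_0$ we have $\tau>\eta$. So Lemma \ref{ift}(iii) applies at every point of $Z_0$, with $\theta=c_0\eta/M$, and $\theta^{-1}\prec1$. Choose a maximal $(\theta/4)$-separated set $\{y_i\}\subset Z_0$ for the ambient distance. Its cardinality is at most $C(\rho/\theta)^{2m}\prec1$.

Call $i$ and $i'$ adjacent if $B_N(y_i,\theta/4)$ and $B_N(y_{i'},\theta/4)$ share a point of $Z_0$. The resulting graph is connected, because $Z_0$ is. For adjacent indices, $D_{y_i}\cap D_{y_{i'}}$ has volume at least $c\theta^{2n}$, by Lelong's inequality. The Euclidean Poincar\'e inequality holds on each patch. Hence the means of $f$ on adjacent patches differ by at most
$$C\theta^{1-2n/p}\|\nabla f\|_{L^p(Z\cap B_N(x,M))}.$$
Let $c_x$ be the mean of $f$ on one of the patches. Summing along paths in the graph, and then over the patches, we get
\begin{equation}\label{shell}
\|f-c_x\|_{L^p(Z\cap\Sigma)}\prec\|\nabla f\|_{L^p(Z\cap B_N(x,M))}.
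\end{equation}

\textbf{Step 3: filling the shell.} This step requires no bound on the geometry of $Z$. In the chart at $x$, formula (\ref{lap}) gives $-\Delta_Z|z|^2\ge1$. For a Lipschitz function $w$ supported in $Z\cap B_N(x,2\rho)$, integration by parts gives
$$\int_Z|w|^p\le\int_Z\la\nabla|w|^p,\nabla|z|^2\ra\le C\rho\int_Z|w|^{p-1}|\nabla w|.$$
Hence $\|w\|_{L^p}\le C\rho\|\nabla w\|_{L^p}$. Take $w=\chi(f-c_x)$, where $\chi=1$ on $B_N(x,\rho)$, $\chi$ is supported in $B_N(x,2\rho)$, and $|\nabla\chi|\le C/\rho$. We obtain
$$\|f-c_x\|_{L^p(Z\cap B_N(x,\rho))}\le C\rho\|\nabla f\|_{L^p(Z\cap B_N(x,M))}+C\|f-c_x\|_{L^p(Z\cap\Sigma)}.$$
Since $\ell\le\rho\le M$, the proposition follows from (\ref{shell}).
\end{proof}

\subsection{An averaging operator}\label{avsec}
We return to the metric $\omega$. Let $\{x_i\}\subset X$ be a maximal $(\ell h/10)$-separated set, and put $B_i=B_N(x_i,\ell/5)$. Choose a partition of unity $\{\chi_i\}$ subordinate to the $B_i$, with $|\nabla^l\chi_i|\le Ch^{-l}$ for $l\le m+1$. By Proposition \ref{lef}, Lelong's inequality and (\ref{mass}),
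\begin{equation}\label{Bi}
\mu(B_i)\ge ch^{2m},\qquad(\mu+\nu+\beta)(B_i)\prec h^{2m}.
\end{equation}
For a function $f$ on $Z$, let $f_i$ be its $\mu$-mean on $B_i$. Define a smooth function on $X$ by
$$Af=\sum_if_i\chi_i.$$

\begin{prop}\label{av}
Let $p\in\{1,2\}$, let $p'$ be the conjugate exponent, and let $\xi=\mu+\nu+\beta$. For $f\in C^\infty(Z)$, $G\in C^\infty(X)$ and $1\le l\le m+1$ we have
\begin{align}
\|Af\|_{L^p(\xi)}&\prec\|f\|_{L^p(\mu)},\label{av0}\\
\|f-Af\|_{L^p(\mu)}&\prec h\|\nabla f\|_{L^p(\mu)},\label{av1}\\
\|\nabla^lAf\|_{L^p(\xi)}&\prec h^{1-l}\|\nabla f\|_{L^p(\mu)},\label{av2}\\
|\E_Z(f,G)-\E_X(Af,G)|&\prec h\|\nabla f\|_{L^p(\mu)}\|\nabla^2G\|_{L^{p'}(\mu+\beta)}.\label{av3}
\end{align}
\end{prop}

\begin{proof}
Jensen's inequality and (\ref{Bi}) give (\ref{av0}). Put $e_i=\int_{B_N(x_i,M)}|\nabla f|^pd\mu$, so that $\sum e_i\le C_J\|\nabla f\|^p_{L^p(\mu)}$. If $B_{i'}$ meets $B_i$, then $B_{i'}\subset B_N(x_i,\ell)$. By Proposition \ref{poin} and (\ref{Bi}),
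$$|f_{i'}-c_{x_i}|^p\prec h^{p-2m}e_i.$$
On $B_i$ we have $Af-c_{x_i}=\sum_{i'}(f_{i'}-c_{x_i})\chi_{i'}$, with a bounded number of nonzero terms. Integrating this function and its derivatives over $B_i$, using Proposition \ref{poin} once more for $f-c_{x_i}$, and summing over $i$, we obtain (\ref{av1}) and (\ref{av2}).

For (\ref{av3}), write
$$\E_Z(f,G)-\E_X(Af,G)=\int(f-Af)\Delta_ZG\,d\mu+\big(\E_Z(Af,G)-\E_X(Af,G)\big).$$
The first term is bounded by (\ref{lap}) and (\ref{av1}). The second is bounded by (\ref{sa2}) and (\ref{av2}) with $l=2$.
\end{proof}

\section{Convergence of the spectrum}

The estimates of Proposition \ref{av} lose a factor $N^{C\alpha}$, so they do not yet give a uniform gap. The point of (\ref{av3}) is that it also gains a factor $h$. We now use this gain to remove the loss.

Let $\phi_0,\phi_1,\dots$ be a real orthonormal basis of $L^2(\nu)$ with $\frac nm\Delta_X\phi_i=\kappa_i\phi_i$, where $\kappa_i=\frac nm\lambda_i(X)$. For $G=\sum b_i\phi_i$ put
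$$\|G\|_l^2=\sum(1+\kappa_i)^lb_i^2.$$
This norm is equivalent to the Sobolev norm of order $l$. Apply the Sobolev embedding $H^{m+1}\subset C^0$ on balls of radius $h$, and sum over a covering of $X$ using (\ref{mass}). For $l\le2$ this gives
\begin{equation}\label{trace}
\|\nabla^lG\|_{L^2(\mu+\beta)}\prec\sum_{i=0}^{m+1}h^i\|G\|_{l+i}.
\end{equation}

Fix a small $\epsilon>0$, and take $\alpha$ so small that every factor $N^{C\alpha}$ below is at most $N^{\epsilon/4}$. Put
$$\Lambda=N^{1-\epsilon},\qquad\delta=N^{-1+\epsilon/2},\qquad E=\operatorname{span}\{\phi_i:\kappa_i\le\Lambda\}.$$
For $G\in E$, the right side of (\ref{trace}) is at most $C\|G\|_l$. Also $\|G\|_1^2\le\|G\|_0\|G\|_2$. So Proposition \ref{sa} gives, for $G\in E$,
\begin{equation}\label{low}
|\E_Z(G)-\E_X(G)|\prec h^2\|G\|_2^2,\qquad\big|\|G\|^2_{L^2(\mu)}-\|G\|_0^2\big|\prec h^2\|G\|_0\|G\|_2.
\end{equation}
In particular, restriction to $Z$ is injective on $E$. We regard $E$ as a subspace of $L^2(\mu)$.

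\begin{lem}\label{high}
If $w\in C^\infty(Z)$ is orthogonal to $E$ in $L^2(\mu)$, then
$$\|w\|^2_{L^2(\mu)}\prec\Lambda^{-1}\E_Z(w),\qquad|\E_Z(w,G)|\prec h\,\E_Z(w)^{1/2}\|G\|_2\quad\text{for all }G\in E.$$
\end{lem}

\begin{proof}
Put $e=\E_Z(w)^{1/2}$ and $F=Aw$. Write $F=F'+F''$, where $F'\in E$ and $F''$ is orthogonal to $E$ in $L^2(\nu)$. By (\ref{av2}),
$$\|F''\|_0\le\Lambda^{-1/2}\E_X(F)^{1/2}\prec\Lambda^{-1/2}e,$$
and for $1\le i\le m+1$,
$$\|F''\|_i\le\Big\|F-\int F\,d\nu\Big\|_i\prec h^{1-i}e.$$
As $h\le\Lambda^{-1/2}$, inequality (\ref{trace}) gives $\|F''\|_{L^2(\mu)}\prec\Lambda^{-1/2}e$. By orthogonality and (\ref{av1}),
$$\|w\|_{L^2(\mu)}\le\|w-F'\|_{L^2(\mu)}\le\|w-F\|_{L^2(\mu)}+\|F''\|_{L^2(\mu)}\prec\Lambda^{-1/2}e.$$
This is the first assertion.

For the second, (\ref{av3}) and (\ref{trace}) show that it suffices to bound $\E_X(F,G)$. Let $H=\frac nm\Delta_XG\in E$. Then $\E_X(F,G)=\int FH\,d\nu$ and $\int wH\,d\mu=0$. By (\ref{sa1}),
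$$|\E_X(F,G)|\le\int|F-w|\,|H|\,d\mu+Ch^2\int|\nabla^2(FH)|\,d\beta.$$
For $l\le2$ we have $\|\nabla^lH\|_{L^2(\mu+\beta)}\prec\Lambda^{l/2}\|G\|_2$. By (\ref{av0}), (\ref{av2}) and the first assertion,
$$\|F\|_{L^2(\beta)}\prec\Lambda^{-1/2}e,\qquad\|\nabla F\|_{L^2(\beta)}\prec e,\qquad\|\nabla^2F\|_{L^2(\beta)}\prec h^{-1}e.$$
Together with (\ref{av1}), these bounds give
$$|\E_X(F,G)|\prec\big(h+h^2(\Lambda^{1/2}+h^{-1})\big)e\|G\|_2\prec he\|G\|_2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{prob} it is enough to treat regular sections. Fix $j\ge1$. We prove (\ref{maineq}) with $2\epsilon$ in place of $\epsilon$.

\textbf{Upper bound for $\lambda_j(Z)$.} Suppose first that $\kappa_j\le\Lambda$. For $G$ in the span of $\phi_0,\dots,\phi_j$ we have $\|G\|_2\le C\kappa_j\|G\|_0$. So (\ref{low}) gives
$$\E_Z(G)\le\kappa_j(1+\delta\kappa_j)\|G\|_0^2,\qquad\|G\|_{L^2(\mu)}^2\ge(1-\delta\kappa_j)\|G\|_0^2.$$
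By the min-max principle, $1/\lambda_j(Z)\ge1/\kappa_j-2\delta$. If $\kappa_j>\Lambda$, then trivially $1/\lambda_j(Z)\ge1/\kappa_j-\Lambda^{-1}$.

\textbf{Lower bound for $\lambda_j(Z)$.} Define $\lambda$ by
$$\frac1\lambda=\frac1{\kappa_j}+N^{-1+2\epsilon}.$$
Decompose $f\in C^\infty(Z)$ as $f=G+w$, where $G=\sum b_i\phi_i\in E$ and $w$ is orthogonal to $E$ in $L^2(\mu)$. Impose the conditions $b_i=0$ for $i<j$. These are at most $j$ linear conditions on $f$.

Since $\lambda\le N^{1-2\epsilon}$, Lemma \ref{high} gives
$$\lambda\|w\|^2_{L^2(\mu)}\le\tfrac12\E_Z(w),\qquad2|\E_Z(w,G)|\le\tfrac12\E_Z(w)+N^{C\alpha}h^2\|G\|_2^2.$$
Combining this with (\ref{low}), we find
\begin{align*}
\E_Z(f)-\lambda\|f\|^2_{L^2(\mu)}&\ge\E_X(G)-\lambda\|G\|_0^2-N^{C\alpha}h^2\big(\|G\|_2^2+\lambda^2\|G\|_0^2\big)\\
&\ge\sum_{i\ge j,\ \kappa_i\le\Lambda}b_i^2\big(\kappa_i-\lambda-\delta\kappa_i^2\big).
\end{align*}
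In the last step we used $\lambda\le\kappa_i$ and $1+\kappa_i\le C\kappa_i$.

Every term of the sum is nonnegative. If $\kappa_i\ge2\lambda$, then $\kappa_i-\lambda\ge\kappa_i/2\ge\delta\kappa_i^2$, because $\delta\Lambda\to0$. If $\kappa_i<2\lambda$, then
$$\kappa_i-\lambda=\kappa_i\lambda\Big(\frac1\lambda-\frac1{\kappa_i}\Big)\ge\tfrac12\kappa_i^2N^{-1+2\epsilon}\ge\delta\kappa_i^2.$$
By the max-min principle, $\lambda_j(Z)\ge\lambda$. In particular $\lambda_1(Z)>0$, so $Z$ is connected. None of the thresholds on $N$ depends on $j$, and the proof is complete.
\end{proof}

\begin{rem}\label{sharp}
For every smooth $Z_N$ of dimension $n$, the supremum over $j$ of the left side of (\ref{maineq}) is at least $c/N$. Indeed, (\ref{MS}) implies Nash's inequality, and hence the bound $Ct^{-n}$ for the heat kernel of $Z_N$ when $t\le1$ \cite[\S2.4]{Dav}. Taking the trace gives $je^{-t\lambda_j(Z_N)}\le CN^kt^{-n}$. So $\lambda_j(Z_N)\ge c(j/N^k)^{1/n}$ for $j\ge CN^k$. For $j=TN^m$ we get $\lambda_j(Z_N)\ge cT^{1/n}N$, whereas Weyl's law gives $\kappa_j\le CT^{1/m}N$. As $n<m$, the claim follows by fixing a large integer $T$.
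\end{rem}

\section{Isoperimetry and diameter}

\begin{proof}[Proof of Theorem \ref{iso}]
Choose $\epsilon>0$ with $m/q\le\frac12-2\epsilon$, and take $\alpha$ so small that every factor $N^{C\alpha}$ below is at most $N^{\epsilon/2}$. Let $s$ be regular, and put
$$v=\mu(\Omega)\le\tfrac12,\qquad P=\Area(\partial\Omega)/\Vol(Z).$$
We must show that $P\ge cv^{1-1/q}$.

\textbf{Case $v\le N^{-m}$.} Here $\Vol(\Omega)\le CvN^k\le CN^{-n}$ is small. Apply (\ref{MS}) to smooth approximations of $1_\Omega$, and absorb the last term. This gives $\Area(\partial\Omega)\ge c\Vol(\Omega)^{1-1/(2n)}$. Since $vN^k\le v^{n/m}$,
$$P/v\ge c(vN^k)^{-1/(2n)}\ge cv^{-1/(2m)}\ge cv^{-1/q}.$$

\textbf{Case $v>N^{-m}$.} Now $v^{-1/q}\le N^{1/2-2\epsilon}$. There is nothing to prove if $P\ge N^{1/2-2\epsilon}v$, so we assume that
\begin{equation}\label{smallP}
hP\le N^{-2\epsilon}v.
\end{equation}
Let $f=1_\Omega$ and $F=Af$. Then $0\le F\le1$ and $|\nabla F|\le C/h$. By smooth approximation, Proposition \ref{av} applies to $f$ with $p=1$ and with $P$ in place of $\|\nabla f\|_{L^1(\mu)}$. Thus
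$$\int|f-F|\,d\mu\prec hP,\qquad h^2\int\big(|\nabla^2F|+|\nabla F|^2\big)\,d\beta\prec hP.$$
Apply (\ref{sa1}) to $F$ and to $F^2$, and use (\ref{smallP}). We get
$$\bar F:=\int F\,d\nu=v(1+o(1)),\qquad\int F^2\,d\nu=v(1+o(1)).$$
Hence $\int(F-\bar F)^2d\nu\ge v/3$.

Solve $\frac nm\Delta_XG=F-\bar F$ on $X$. The $W^{2,q}$ estimate with $q>2m$, and the Schauder estimate, give
$$\|\nabla G\|_\infty\le C\|F-\bar F\|_{L^q(\nu)}\le Cv^{1/q},\qquad\|\nabla^2G\|_\infty\le C\|F\|_{C^{0,2\epsilon}}\le CN^\epsilon.$$
By (\ref{av3}) and (\ref{smallP}),
$$\frac v3\le\E_X(F,G)\le P\|\nabla G\|_\infty+N^{C\alpha}hP\|\nabla^2G\|_\infty\le CPv^{1/q}+CN^{-\epsilon/2}v.$$
For large $N$ this gives $P\ge cv^{1-1/q}$, with $c$ independent of $\alpha$ and $J$. Proposition \ref{prob} now yields the isoperimetric inequality with overwhelming probability. The bound on the Cheeger constant follows because $v\le1$.

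By approximation the inequality extends to sets of finite perimeter. Let $v(t)$ be the $\mu$-measure of an intrinsic ball of radius $t$ in $Z$. By the coarea formula, $v'(t)\ge cv(t)^{1-1/q}$ for almost every $t$ with $v(t)\le\frac12$. Hence $v(t)^{1/q}\ge ct/q$ in this range, and so $v(q/c)>\frac12$. Any two intrinsic balls of radius $q/c$ therefore meet, and the diameter of $Z$ is at most $2q/c$.
\end{proof}

\end{document}
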